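\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Small breathers for algebraic potentials]{Small breathers single out the sine-Gordon equation among algebraic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Klein-Gordon equation
$$
\partial_t^2u-\partial_x^2u+F'(u)=0
$$
on the line, with an even, focusing, analytic potential such that $F$ and $F'$ are algebraically dependent. This covers all such algebraic functions of $u$, of $e^{u}$ or of $e^{iu}$. We prove that single-bump breathers with frequencies tending to the mass exist only for the sine-Gordon equation. Earlier results concern generic nonlinearities or perturbations of the sine, whereas this one has no exceptional set and no closeness assumption. The proof is arithmetic. Breathers force a gap in the set of poles of a formal series. A $p$-adic maximum principle converts the gap into the vanishing of many reflection coefficients of a Schr\"odinger operator, and this leads to a Painlev\'e property which identifies the sine.
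\end{abstract}

\maketitle

\section{Introduction and results}

The subject of this paper is the Klein-Gordon equation
\begin{equation}\label{kg}
\partial_t^2u(x,t)-\partial_x^2u(x,t)+f(u(x,t))=0,\qquad x,t\in\R,
\end{equation}
with potential $F(u)=\int_0^uf$, under the standing assumption
\begin{itemize}
\item[(H)] $f$ is odd and real analytic on an interval around $0$, with $f'(0)=1$ and $f'''(0)<0$.
\end{itemize}
For $f=\sin$ there is a breather, that is, a localized time-periodic solution, for each frequency $\omega\in(0,1)$, cf.~\cite{akns}. Its amplitude tends to $0$ as $\omega\to1$. It has long been expected that, up to scaling, no other analytic nonlinearity has such small breathers.

\medskip

This expectation is the background of the work on heterogeneous media. Breathers were constructed for periodic coefficients in \cite{bcls,hr}, and on the necklace graph by Maier \cite{maier} and by Maier, Reichel and Schneider \cite{mrs}. There all odd multiples of the frequency lie in spectral gaps. On the line the harmonics $3\omega,5\omega,\dots$ lie in the continuous spectrum, and a breather exists only if none of them radiates. The radiation of a small pulse is exponentially small, so it is hard to show that it is present.

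\medskip

Segur and Kruskal \cite{sk} treated this question by matched asymptotics and numerics. Birnir, McKean and Weinstein \cite{bmw} and Denzler \cite{d1,d2} showed that the sine-Gordon breather family does not persist under nontrivial analytic perturbations. Kichenassamy \cite{kich} characterized the sine-Gordon equation by the absence of all poles in a formal series. Small breathers which are odd in $x$ are excluded in \cite{kmm}, and the shape of hypothetical small breathers is described in \cite{km}. Closest to our result is the theorem of Gomide, Guardia, Seara and Zeng \cite{ggsz}. Under (H) it excludes small single-bump breathers whenever a Stokes constant is nonzero, and it shows that this is the case for generic $f$. It does not determine the exceptional nonlinearities.

\medskip

We determine the nonlinearities with small breathers in a class which contains many of the standard models. The notion of breather is fixed in Definition~\ref{def} below.

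\begin{thm}\label{main}
Assume {\rm(H)} and $P(F,F')=0$ for some nonzero polynomial $P$. Let $\delta>0$. If \eqref{kg} has $\delta$-single-bump breathers for a sequence of frequencies $\omega<1$ tending to $1$, then $f(u)=\sin(bu)/b$ for some $b>0$.
\end{thm}

A relation $P(F,F')=0$ holds whenever $F$ is an algebraic function of $u$, of an exponential, or of an elliptic function. Thus the theorem excludes small single-bump breathers for all polynomials and all double sine-Gordon nonlinearities satisfying (H), and for the potentials
$$
\tfrac12\tanh^2u,\qquad \sqrt{1+u^2}-1,\qquad \frac{u^2}{2(1+u^2)},\qquad \frac{1-\sqrt{1-a\sin^2u}}{a}\quad(0<a<1).
$$
No Stokes constant is computed, and the result applies even if the constant of \cite{ggsz} vanishes.

\begin{rem}
We do not settle the question for arbitrary analytic $f$. Nonlinearities which are not odd, breathers with several bumps, and frequencies away from $1$ are not treated either.
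\end{rem}

\begin{definition}\label{def}
A breather of frequency $\omega$ is a nonzero real $C^2$-solution of \eqref{kg} with $u(x,t+\pi/\omega)=-u(x,t)$ and
$$
\int_0^{\pi/\omega}\bigl((\partial_xu)^2+(\partial_tu)^2\bigr)\,dt\to0\quad\text{as }|x|\to\infty .
$$
It is $\delta$-single-bump if $M(x)=\int_0^{\pi/\omega}u^2\,dt$ satisfies $M(x_2)\ge\delta\min\{M(x_1),M(x_3)\}$ for all $x_1<x_2<x_3$.
\end{definition}

A large part of the proof needs no algebraic relation. Call $f$ \emph{arithmetic} if there are a number field $\K$ and $D\in\N$ such that each $D^nf^{(n)}(0)$ is an algebraic integer of $\K$ whose conjugates have modulus at most $(Dn)^{Dn}$. Let $v=Z+O(Z^3)$, with $Z=e^x$, be the convergent series solving $v''=f(v)$, and put $q=f'(v)$. The second theorem says that small breathers force a Painlev\'e property on this stationary solution.

\begin{thm}\label{painleve}
Let $f$ be arithmetic, satisfy {\rm(H)}, and have breathers as in Theorem~\ref{main}. Suppose that $q$ is meromorphic with finitely many poles in $|Z|<R_0$ and continues holomorphically to an annulus $R_0\le|Z|<R_0'$ cut along finitely many radii. Then $dv/dZ$ and $q$ are meromorphic in a neighbourhood of $|Z|\le R_0$.
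\end{thm}

The main new tool is Theorem~\ref{arith}. Breathers exclude the poles of the formal series of \cite{kich} only near the small-amplitude limit, where they are created at high order and cannot be computed. In the $p$-adic topology, however, these excluded positions are close to poles which can be analyzed. We show that the residues at the latter are so highly divisible by $p$ that they vanish. Comparing an analytic upper bound with an arithmetic lower bound is the usual pattern of transcendence proofs. Number theory enters the breather problem in a different way in \cite{d2}. The link between such residues and reflectionless potentials is known in particle physics \cite{vol}, and the inverse spectral formula which we use goes back to Gasymov \cite{gas}.

\medskip

Section~\ref{sec:series} introduces the formal series. In Section~\ref{sec:framework} we derive the pole gap from the existence of breathers, for every $f$ satisfying (H). Section~\ref{sec:arith} contains the $p$-adic argument, and Section~\ref{sec:cont} the proof of Theorem~\ref{painleve}. Theorem~\ref{main} is completed in Section~\ref{sec:class}. Two auxiliary lemmas are proved in the Appendix.

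\section{Properties of the two-wave series}\label{sec:series}

After rescaling $u$ we have
$$
f(u)=u+h(u),\qquad h(u)=\sum_{n\ge3\text{ odd}}f_nu^n,\qquad f_3=-\tfrac23,
$$
and the sine becomes $\frac12\sin2u$. We write
$$
\omega^2=1-\tau,\quad \tau=\eps^2,\quad c=1-2\tau,\quad \zeta=e^{i\omega t},\quad y=e^{-\eps x},
$$
so that $\partial_x^2=\tau(y\partial_y)^2$ and $-\partial_t^2=(1-\tau)(\zeta\partial_\zeta)^2$. Square brackets denote the extraction of a coefficient.

With $Z=y\zeta$ and $W=y/\zeta$, a formal series $V=\sum a_{jk}Z^jW^k=Z+W+\dots$ solves \eqref{kg} if and only if
\begin{equation}\label{rec}
d_{j+k,j-k}\,a_{jk}=[Z^jW^k]\,h(V),\qquad d_{N,n}:=n^2-1+\tau(N^2-n^2).
\end{equation}
This determines the $a_{jk}$ as rational functions of $\tau$, and $a_{jk}=0$ for even $j+k$. The condition on which everything rests is
\begin{equation}\label{gap}
\text{for some $\tau_0>0$, no $a_{jk}$ has a pole in $0<|\tau|<\tau_0$.}\tag{Gap}
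\end{equation}
It makes sense for complex $f_n$ as well.

The divisor $d_{j+k,j-k}=j^2+k^2-2cjk-1$ vanishes at
$$
c_{j,k}=\frac{j}{2k}+\frac{k^2-1}{2jk}.
$$
Fix $k\ge1$ and let $J$ be large. Then no other divisor with $j'\le J$, $k'\le k$ and $j'+k'\ge2$ vanishes at $c_{J,k}$. Indeed, $c_{j',k'}=c_{J,k}$ gives $j'/k'-J/k=O(1/J)$, hence $j'/k'=J/k$, and then $k'=k$. We may therefore define the \emph{amplitude}
$$
\cA_{J,k}=[Z^JW^k]\,h(V)\big|_{c=c_{J,k}} .
$$
The residue of $a_{Jk}$ at the corresponding value of $\tau$ is $\cA_{J,k}/(4Jk)$.

\begin{lem}\label{height}
Let $f$ be arithmetic and fix $k$. There is $C$ such that for large $J$, every prime $p$ and every embedding $\K\to\C_p$, either $\cA_{J,k}=0$ or $|\cA_{J,k}|_p\ge\exp(-CJ\log^2J)$.
\end{lem}

\begin{proof}
Let $N=J+k$. Iterating \eqref{rec} writes $\cA_{J,k}$ as a sum over at most $C^N$ planar rooted trees with $J$ leaves $Z$ and $k$ leaves $W$. A vertex with $n$ children carries a factor $f_n$, and these $n$ add up to at most $2N$. An inner vertex other than the root, with $j'$ leaves $Z$ and $k'$ leaves $W$ above it, also carries $1/d_{j'+k',j'-k'}$. Vertices with the same $(j',k')$ have disjoint sets of leaves. Hence multiplication by the nonzero integer
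$$
D^{2N}(2N)!\prod_{(j',k')}\bigl(2Jk\,d_{j'+k',j'-k'}\bigr)^{\lfloor N/(j'+k')\rfloor}
$$
turns $\cA_{J,k}$ into an algebraic integer with conjugates bounded by $\exp(CJ\log^2J)$. If it is nonzero, then its $p$-adic absolute value is at least the reciprocal of the modulus of its norm.
\end{proof}

\section{The functional analytic framework for small breathers}\label{sec:framework}

\begin{thm}\label{gapthm}
If $f$ satisfies {\rm(H)} and has breathers as in Theorem~\ref{main}, then \eqref{gap} holds.
\end{thm}

Let $\sigma=\eps/\cosh\eps x$, so that $\partial_x^2\sigma^N=\tau N^2\sigma^N-N(N+1)\sigma^{N+2}$. We use series
$$
U=\sum_{N,n\text{ odd},\ |n|\le N}u_{N,n}\sigma^N\zeta^n,\qquad u_{N,-n}=u_{N,n},
$$
with the submultiplicative norms $\|U\|_r=\sum|u_{N,n}|r^N$. Equation \eqref{kg} becomes
\begin{equation}\label{recU}
d_{N,n}u_{N,n}-(N-1)(N-2)u_{N-2,n}=[\sigma^N\zeta^n]\,h(U).
\end{equation}
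We first solve this system after omitting one equation in each higher harmonic. Let $\eta>0$ be small, let $\tau\in\C$ with $|\tau|<\eta^4$, and put
$$
r=|\tau+(1-\tau)\eta^2|^{1/2}\in[\eta/2,2\eta],\qquad U_0=\sigma(\zeta+\zeta^{-1}).
$$
For $|n|\ge3$ let $N_n$ be the least odd $N>0$ with $n^2-1\le\eta^2(N^2-1)$. It is comparable to $|n|/\eta$.

\begin{lem}\label{counter}
There is exactly one $U$ with $\|U-U_0\|_r\le\eta^{3/2}$ which satisfies \eqref{recU} for all $(N,n)$ other than the pairs $(N_n,n)$, $|n|\geq3$. Its coefficients are holomorphic in $|\tau|<\eta^4$.
\end{lem}

\begin{proof}
Fix $|n|\ge3$ and consider $d_{N,n}\psi_N-(N-1)(N-2)\psi_{N-2}=b_N$ for $N\ne N_n$. We have $d_{N,n}=(N^2-1)(\tau+(1-\tau)s)$ with $s=(n^2-1)/(N^2-1)$. Since $|\tau+(1-\tau)s|$ is convex in $s$,
\begin{align*}
|d_{N,n}|&\ge\max\{(N^2-1)r^2,(n^2-1)/2\}&&\text{for }N<N_n,\\
|d_{N,n}|&\le(N^2-1)r^2&&\text{for }N\ge N_n.
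\end{align*}
Put $\hat\psi_N=r^N|\psi_N|$ and $\hat b_N=r^N|b_N|$. Below $N_n$ we solve forward and get
$$
\hat\psi_N\le\hat\psi_{N-2}+2\hat b_N/(n^2-1).
$$
Above $N_n$ we solve backward, first for finitely supported $b$, and get
$$
(N-2)(N-1)\hat\psi_{N-2}\le N(N+1)\hat\psi_N+r^{-2}\hat b_N .
$$
Together these give $\sum\hat\psi_N\le C\eta^{-1}\sum\hat b_N$, so the solution operator extends to all summable $\hat b$. The summable solution is unique, since a nonzero homogeneous solution grows geometrically by $|\tau|<r^2$.

Write $U=U_0+\Psi$ and $\tilde h=h(U)+\frac23U_0^3+2U_0^2\Psi$. Equation \eqref{recU} is trivial for $(1,1)$, and for $(N+2,1)$ it reads
$$
\bigl(6-N(N+1)\bigr)\psi_{N,1}=-d_{N+2,1}\psi_{N+2,1}-2\psi_{N,3}+[\sigma^{N+2}\zeta]\tilde h .
$$
The factor on the left has modulus at least $(N+2)^2/5$. It has modulus at least $6$ for $N\ge3$, and $\psi_{1,3}=0$. We have thus obtained a fixed point equation for $\Psi$.

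On the ball of radius $\eta^{3/2}$ the Lipschitz constants of $h$ and $\tilde h$ are $O(\eta^2)$ and $O(\eta^{5/2})$. Hence the fixed point map has Lipschitz constant $\frac13+O(\eta^{1/2})$, and it sends $0$ to an element of norm $O(\eta^2)$. The contraction principle applies. The coefficients of the iterates, and of their limit, are holomorphic by Vitali's theorem.
\end{proof}

The omitted equations leave a residual
$$
R=\partial_x^2U-\partial_t^2U-f(U)=\sum_{|n|\ge3}R_n(\tau)\sigma^{N_n}\zeta^n,
$$
where $R_n$ is holomorphic and $|R_n|\le CN_n^2r^{-N_n}$.

\begin{proof}[Proof of Theorem~\ref{gapthm}]
Let $u$ be one of the breathers, with $\eps$ small. For functions of $t$ let $\|\cdot\|$ be the sum of the moduli of the Fourier coefficients.

\smallskip\noindent
\emph{Step 1: A solution on a complex domain.} Let $U^*$ and $R^*$ be given by Lemma~\ref{counter} for a fixed $\eta^*$ so small that all $N_n\ge102$. Then $\|U^*\|\le3|\sigma|$ and $\|R^*\|\le C|\sigma|^{102}$ for $|\sigma|\le\eta^*/4$. For $x=\xi+i\xi'$ put
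$$
m(x)=|\sigma(\max\{\xi,0\}+i\xi')|,\qquad \Omega=\{x:\ \xi>-1,\ m(x)<\varrho\},
$$
with $\varrho$ small and fixed. Let $S(s)=\eps^{-1}\sinh\eps s$. From $|\sigma|^{-2}=\eps^{-2}(\sinh^2\eps\xi+\cos^2\eps\xi')$ we obtain $|\sigma|\le m$ and $\Omega+[0,\infty)\subset\Omega$. For $\xi,s\ge0$ we also obtain $m(x+s)^{-2}\ge m(x)^{-2}+S(s)^2$. Since $S'\ge1$,
$$
\int_0^\infty S(s)\,m(x+s)^{102}\,ds\le\Bigl(\frac{\cosh\eps}{100}+C\varrho\Bigr)m(x)^{100}\le\frac{m(x)^{100}}{50}\qquad(x\in\Omega).
$$
Let $G(s)$ multiply the $n$-th harmonic by $\sinh(\lambda_ns)/\lambda_n$, where $\lambda_n^2=1-n^2\omega^2$. On odd harmonics its norm is at most $S(s)$. On the ball of radius $4m$ the Lipschitz constant of $h$ is at most $40m^2$. Hence
$$
w(x)=\int_0^\infty G(s)\bigl(h(U^*+w)-h(U^*)-R^*\bigr)(x+s)\,ds
$$
has a holomorphic solution on $\Omega$ with $\|w\|\le Cm^{100}$, uniformly in $\eps$. The function $U^*+w$ solves \eqref{kg} and changes sign under $x\mapsto x+i\pi/\eps$.

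\smallskip\noindent
\emph{Step 2: The breather is a translate of this solution.} The integral of $(\partial_xu)^2+(\partial_tu)^2-2F(u)$ over a period does not depend on $x$, so it is zero. Let $a(x)$ be the first Fourier coefficient of $u$. As $n^2\omega^2>1$ for $|n|\ge3$, we get $\|u(x,\cdot)\|_{H^1}\le C|a(x)|$ for large $x$. Thus $a''=(\eps^2+O(|a|^2))a$ and $a\to0$. It follows that $a=be^{-\eps x}+O(e^{-3\eps x})$, where $b\ne0$ because $u\ne0$. The higher harmonics are $O(e^{-3\eps x})$ by variation of constants.

After a translation in $x$ and $t$ we therefore have $u-U^*-w=O(e^{-3\eps x})$. The integral equation shows that this difference vanishes for large $x$, and hence for all $x>-1$. Gronwall's inequality then gives $\|u-U^*\|=O(\eps^{100})$ for real $x\ge-C_1/\eps$, for every fixed $C_1$.

\smallskip\noindent
\emph{Step 3: Symmetry.} Step 2 applies to $u(-x,t)$ too, so $u(2x_0-x,t)=u(x,t+t_0)$ for some $x_0,t_0$. In particular $M(2x_0)=M(0)$. For $x\ge-C_1/\eps$ we have $M=\mathcal M(\sigma^2)+O(\eps^{100})$, where $\mathcal M(0)=0$ and $\mathcal M'$ lies between two positive constants. The single-bump condition therefore gives $x_0\ge-C(\delta)/\eps$. Then $M(2x_0)=M(0)$ gives $\sigma(2x_0)^2=\eps^2+O(\eps^{100})$, so $x_0\to0$ as $\eps\to0$. Since $a(x_0)\neq0$, the shift $t_0$ is a period. Thus $\tilde u=u(\cdot+x_0,\cdot)$ is even in $x$.

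\smallskip\noindent
\emph{Step 4: Conclusion.} The function $\tilde u$ is holomorphic near $\{\xi\ge0,\ |\sigma|\le\varrho/2\}$, even, and antiperiodic under $x\mapsto x+i\pi/\eps$. Hence it is an odd holomorphic function of $\sigma$ in $|\sigma|<\varrho/2$, bounded uniformly in $\eps$. Its coefficients satisfy all equations \eqref{recU}. By induction on $N$ they vanish for $|n|>N$.

The coefficient $u_{1,1}=e^{-\eps x_0}u^*_{1,1}$ is close to $1$, and equation $(3,1)$ gives $u_{1,1}^3-u_{1,1}=O(\eps^2)$. So $u_{1,1}\to1$. By Cauchy's estimates $\|\tilde u-U_0\|_r\le Cr^3+o(1)$ for $r\le\varrho/4$. For a fixed small $\eta$, the function $\tilde u$ is therefore the series $U$ of Lemma~\ref{counter}.

Hence each $R_n$ vanishes on a sequence $\tau\to0$, and so vanishes identically. Thus $U$ solves \eqref{kg} for all $|\tau|<\eta^4$. Substituting $\sigma=y/(1+y^2/(4\tau))$ and rescaling $y$ by $u_{1,1}\ne0$ produces the series $V$. Its coefficients are therefore holomorphic in $0<|\tau|<\eta^4$.
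\end{proof}

\section{Arithmetic part of Theorem~\ref{main}}\label{sec:arith}

From now on $f$ may have complex coefficients. Let $\mathcal G$ be the set of integers $n=2mp+1$ with $m\ge1$, $p$ prime and $n\le p^{1.01}$.

\begin{thm}\label{arith}
Let $f$ be arithmetic and satisfy \eqref{gap}. For each $k\ge1$ we have $\cA_{n+k,k}=0$ for all sufficiently large $n\in\mathcal G$.
\end{thm}

\subsection{The first harmonic as a variable}
To remove the poles at $\tau=0$ we replace $y$ by $A=[\zeta]V=y+O(y^3)$. Then $V$ becomes
$$
Y=A(\zeta+\zeta^{-1})+\sum_{N,n\text{ odd},\ 3\le|n|\le N}w_{N,n}A^N\zeta^n .
$$
Each $w_{j+k,j-k}$ with $j>k$ equals $a_{jk}$ plus a polynomial in the $a_{j-i,k-i}$ and $a_{i+1,i}$ with $1\le i\le k$. So the $w_{N,n}$ inherit \eqref{gap}, and $w_{J+k,J-k}$ has the same principal part as $a_{Jk}$ at $c=c_{J,k}$.

Let $\gamma_N=[A^N\zeta]h(Y)$. The first harmonic of \eqref{kg} gives $\partial_x^2=Q\partial_A^2+\frac12Q'\partial_A$ with
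$$
Q=\tau A^2+\sum_{N\ge3}\frac{2\gamma_N}{N+1}A^{N+1}=\tau A^2-A^4+\dots
$$
The other harmonics give the recursion
\begin{equation}\label{recw}
d_{N,n}w_{N,n}=[A^N\zeta^n]h(Y)-\sum_{\substack{M+M'=N+1\\ M,M'\ge3}}\gamma_{M'}\Bigl(M+\frac{2M(M-1)}{M'+1}\Bigr)w_{M,n}.
\end{equation}

\subsection{Small divisors}
Let $p$ be a large prime and embed $\K$ in $\C_p$. In the rest of this section $|\cdot|$ is the $p$-adic absolute value, with $|p|=1/p$, and $|\cdot|_\infty$ is the ordinary one. We have $|f_k|\le1$ for $k<p$, and $|f_k|\le p^{k/(p-1)}$ for all $k$. Put
$$
L=p^{1.02},\qquad \ell=p^{1.08},\qquad \varrho=p^{-\lceil p^{0.99}\rceil}.
$$
A \emph{site} is an odd pair $(N,n)$ with $3\le|n|_\infty\le N\le\ell$. The harmonic $n$ of a site is \emph{resonant} if $p\mid n^2-1$. Then $n=\nu\pm1$ with $0\ne\nu\in2p\Z$, and $|n^2-1|=1/p$. If $n$ is not resonant, then $|d_{N,n}|=1$ for $|\tau|<1$. In particular the $w_{N,n}$ with $N<p$ are analytic and bounded by $1$ on this disc.

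A \emph{pole} will mean a pole $\tau_*$, with $|\tau_*|<1$, of some $w_{N,n}$ with $N\le\ell$. It has the form $-(n^2-1)/(N^2-n^2)$ for a site with resonant $n$. Hence $|\tau_*|=1/p$, while $|\tau_*|_\infty\ge\tau_0$ by \eqref{gap}. We work on the circles
\begin{equation}\label{circles}
|\tau|=p^{-2/3},\qquad |\tau-\tau_*|=p^{-20},\qquad |\tau-\tau_*|=\varrho ,
\end{equation}
where $\tau_*$ is a pole, and write $\|\cdot\|$ for the supremum on the circle in question. On a circle around $\tau_*$ this is the size of the largest term of the Laurent series, cf.~\cite[Chapter 6]{rob}. So the principal part $\pp$ at $\tau_*$ satisfies
\begin{equation}\label{ppest}
\|\pp a\|\le\|a\|,\qquad \|\pp(ab)\|\le\max\{\|\pp a\|\|b\|,\|a\|\|\pp b\|\},
\end{equation}
and $|\pp a|\le\|\pp a\|$ everywhere outside the circle.

Each $|d_{N,n}|$ is constant on each circle \eqref{circles}, as the estimates below show. Call a site \emph{small} if $|d_{N,n}|<|\tau|$. Then $n$ is resonant and determines $N^2$ modulo $p$. So there are $O((\ell/p)^2)=O(p^{0.16})$ small sites. We claim that
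\begin{equation}\label{B}
B:=\prod_{\text{small sites}}|\tau|/|d_{N,n}|=p^{o(p)}.
\end{equation}
On the first circle $|d_{N,n}|\ge1/p$. For the other two, note that $d_{N,n}(\tau_*)$ is a rational number with numerator at most $\ell^4$. If it is nonzero, then $|d_{N,n}|=|d_{N,n}(\tau_*)|\ge p^{-5}$. If it is zero, then $|d_{N,n}|$ is the radius and $(N/n)^2=1+(1-n^{-2})/|\tau_*|_\infty$. Two sites of this last kind with $0<n<n'$ satisfy
$$
\frac1{nn'}\le\frac{N'}{n'}-\frac Nn\le\frac{n^{-2}-n'^{-2}}{2\tau_0}.
$$
Thus $n'/n-n/n'\ge2\tau_0$, and there are only $O(\log p)$ such sites. This proves \eqref{B}.

Call a pole \emph{near} if it is a zero of $d_{N,n}$ for some site with $|n|_\infty\le L$, and \emph{far} otherwise.

\begin{lem}\label{apriori}
Let $s=|\tau|^{1/2}$. On each circle \eqref{circles} we have $\|w_{N,n}\|s^N\le p^{-p/10}$ for $p/2<N\le\ell$. Around a far pole we have $\|\pp w_{N,n}\|s^N\le p^{-L/200}$ for all sites.
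\end{lem}

\begin{proof}
Let $\chi(n)$ be the length of $\{z\in[0,|n|_\infty]:\dist(z,2p\Z)>10\}$, and put $\lambda(n)=p^{\chi(n)/100}$. Then $\chi$ is $1$-Lipschitz and $\lambda(n+n')\le p\lambda(n)\lambda(n')$. We show by induction on $N>p/2$ that the \emph{size} $\|w_{N,n}\|s^N\lambda(n)$ is at most $p^{-p/10}$.

The right side of \eqref{recw} is a sum of monomials in the $w_{N',n'}$, where $w_{1,\pm1}=1$. Each coefficient is some $f_k$ times a rational number. This number is $p$-integral unless $p\mid M'+1$, and then its absolute value is at most $p$. Call a factor \emph{high} if $N'>p/2$; the other factors are bounded by $1$. The \emph{contribution} of a monomial is its norm times $s^N\lambda(n)$, times $s^{-2}$ if $n$ is resonant. Recall that $p^{-1/2}\le s\le p^{-1/3}$.

(a) Without a high factor, the contribution is at most $p^2(sp^{1/50})^N\le p^{-p/9}$.

(b) Suppose that $w_{N',n'}$ is the only high factor, and let $j=N-N'\ge2$. We claim that the ratio of the contribution to the size of this factor is at most $1$. If the factor occurs in $\gamma_{M'}$, then $|n|_\infty\le M\le\min\{p/2,j-1\}$. So $n$ is not resonant, $j\ge4$, and the ratio is at most $p(sp^{1/50})^j$. In all other cases $|n-n'|_\infty\le j$. For $j\ge10$ the ratio is at most $p^2(sp^{1/50})^j$. For $j\le8$ the coefficient is $p$-integral. The ratio is then at most $(sp^{1/100})^j$ for nonresonant $n$. For resonant $n$ it is at most $s^{j-2}$, because $\lambda(n)=\lambda(n')$.

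(c) With two or more high factors, the induction hypothesis bounds the contribution by $p^{-p/20}$ times the size of any one of them.

By the ultrametric inequality, the running maximum of the sizes can grow beyond $p^{-p/9}$ only at a small site, and there by at most the factor $|\tau|/|d_{N,n}|$. So it stays below $Bp^{-p/9}\le p^{-p/10}$.

Now let $\tau_*$ be far. At a site with $d_{N,n}(\tau_*)=0$ we have just shown $\|\pp w_{N,n}\|s^N\le1/\lambda(n)\le p^{-L/101}$. At the other sites we use \eqref{ppest} and repeat (b) and (c) with $\lambda\equiv1$. Monomials of type (a) have no principal part. This gives the bound $Bp^{-L/101}$.
\end{proof}

The next lemma uses that, by \eqref{gap}, there are far fewer than $\ell$ near poles.

\begin{lem}\label{top}
On the circle $|\tau-\tau_*|=p^{-20}$ around any pole, $\|w_{N,n}\|p^{-N/2}\le p^{-L/300}$ for $\ell/2\le N\le\ell$.
\end{lem}

\begin{proof}
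A near pole comes from a site with resonant $n$, $|n|_\infty\le L$, and $N\le C|n|_\infty$ by \eqref{gap}. So there are $O(L^2/p)$ near poles $\tau_i$. The polynomial
$$
T(\tau)=\prod_i\Bigl(\frac{\tau-\tau_i}{p}\Bigr)^{\lceil p^{0.03}\rceil}
$$
has degree $O(p^{1.07})=o(\ell)$. We have $|T|\le1$ for $|\tau|\le1/p$, and $|T|\le p^{-L/2}$ for $|\tau-\tau_i|=\varrho$.

Let $\phi=Tw_{N,n}$. By Lemma~\ref{apriori}, the principal part of $\phi$ at any pole, near or far, is bounded by $p^{N/2-L/200}$ at distance $\ge\varrho$ from that pole. On $|\tau|=p^{-2/3}$ the same lemma gives $|\phi|\le p^{(\deg T+N)/3}\le p^{N/2-L}$. Subtract all principal parts from $\phi$ and apply the maximum principle in $|\tau|\le p^{-2/3}$. It follows that $|\phi|\le p^{N/2-L/200}$ on the circle in the statement.

On this circle every factor $(\tau-\tau_i)/p$ has absolute value at least $p^{-19}$. It is a unit unless $\tau_i$ comes from a small site. Hence $|T|\ge p^{-o(p)}$ there.
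\end{proof}

\subsection{The linearized operator}
It remains to carry this smallness down to low degrees. The linearization of \eqref{kg} at $Y$ is
$$
\cL=Q\partial_A^2+\tfrac12Q'\partial_A+(1-\tau)(\zeta\partial_\zeta)^2-f'(Y).
$$
Let $\cL_0$ be obtained by discarding the terms which raise the degree in $A$ by more than $30$. For $\psi=\sum\psi_{N,n}A^N\zeta^n$ put
$$
\|\psi\|_*=\max|\psi_{N,n}|r^N,\qquad r=p^{-1/2+50/p}.
$$

\begin{lem}\label{linear}
Let $|\tau|=1/p$ and $\nu\in2p\Z$, and let $\Pi$ be the projection onto the harmonics with $|n-\nu|_\infty\le31$. If $\psi=\Pi\psi$ contains only odd $N,n$ with $p\le N\le\ell$, then $\|\psi\|_*\le p^4\|\Pi\cL_0\psi\|_*$.
\end{lem}

\begin{proof}
\emph{Step 1: Reduction to $2\times2$ blocks.} For odd $N\in\Z$ we take as unknowns of index $N$
$$
\alpha_N=\psi_{N,\nu+1}+\psi_{N,\nu-1},\qquad \beta_N=\psi_{N,\nu+1}-\psi_{N,\nu-1},
$$
with weight $r^N$, and the remaining $\psi_{N,n}$, with weight $p^{1/2}r^N$. To $\alpha_N$ and $\beta_N$ we attach the sum and the difference of $[A^{N+2}\zeta^{\nu\pm1}]\cL_0\psi$. To the remaining $\psi_{N,n}$ we attach $[A^N\zeta^n]\cL_0\psi$. These expressions get the same weights, so their weighted norm is at most $p\|\Pi\cL_0\psi\|_*$.

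Since $f'(Y)=1-2A^2(\zeta+\zeta^{-1})^2+O(A^4)$, the resulting matrix has the diagonal entries
$$
-(N-2)(N+3),\qquad -(N-1)(N+2),\qquad d_{N,n},
$$
and the last of these is a unit. The other entries are $p$-integral and of three kinds.
\begin{itemize}
\item[(i)] Entries leading from $\alpha_{N+2},\beta_{N+2}$ to $\alpha_N,\beta_N$. They lie in the ideal $(\nu,\tau)$, so their weighted size is at most $p^{-1}r^{-2}=p^{-100/p}$.
\item[(ii)] Entries leading from $\psi_{N,\nu\pm3}$ to $\alpha_N,\beta_N$, of weighted size $p^{-1/2}$.
\item[(iii)] Entries raising the index by $2j\ge2$, of weighted size at most $p^{1/2}r^{2j}$.
\end{itemize}
Call an unknown \emph{critical} if its diagonal entry is not a unit. The critical unknowns form one pair for each $z\in p\Z$: it is $(\alpha_{z-3},\beta_{z+1})$ for even $z$, and $(\beta_{z-2},\alpha_{z+2})$ for odd $z$.

We eliminate the other unknowns by a Neumann series, which has weighted norm at most $1$. The entries of the reduced matrix are sums over paths through noncritical unknowns. By (i)--(iii), entries between different pairs have weighted size at most $p^{-40}$. We claim that the unweighted block of the pair at $z$ is
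\begin{equation}\label{block}
\begin{pmatrix}c_1z+O(p^2)&O(p^2)\\ O(p)&c_2z+O(p^2)\end{pmatrix},\qquad c_1c_2=-15,
\end{equation}
where $O(p^i)$ stands for a number of absolute value at most $p^{-i}$. If the pair meets the support of $\psi$, then $0<z<p^2$ and so $|z|=1/p$. The inverse of the block then has weighted norm at most $p^3$. Applying this to the pair which contains the largest critical unknown proves the lemma.

\smallskip\noindent
\emph{Step 2: The block.} A path with two steps of kind (i) is $O(p^2)$. This accounts for the upper right entry, which lowers the index by $4$. There are finitely many other paths within a pair, and they are not affected by the truncations. Their values are rational functions of $(z,\nu,\tau)$ over $\K$ which are regular at $0$ and do not depend on $p$. So it suffices to find their Taylor expansions to first order.

The symmetry $\zeta\mapsto\zeta^{-1}$ reverses the signs of $\nu$ and $\beta_N$. Hence the off-diagonal entries of the block are odd in $\nu$, and the diagonal entries are even. For $\nu=\tau=0$ there are no closed paths, so the diagonal entries are the original ones. These give $c_1z$ and $c_2z$. It remains to show that the diagonal entries vanish for $z=\nu=0$, as formal series in $\tau$.

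For this we let $\cL$ act on the series in $\K[\zeta^{\pm1}]((A))[[\tau]]$ with odd harmonics. It preserves the parity in $A$ and the parity under $\zeta\mapsto\zeta^{-1}$. Each of the four resulting classes contains exactly one of $\beta_1,\alpha_2,\beta_{-2},\alpha_{-3}$. In each class there is a unique $\psi$ with critical unknown $1$ which solves all noncritical equations. The diagonal entry is the value of the critical equation at $\psi$.

Put $S=\sqrt{-Q}=A^2(1-\tau A^{-2}+\dots)^{1/2}$, so that $Q\partial_A^2+\frac12Q'\partial_A=-(S\partial_A)^2$. By translation invariance, $\cL$ annihilates $Y_1=\zeta\partial_\zeta Y$ and $Y_2=S\partial_AY$. So the entries for $\beta_1$ and $\alpha_2$ vanish. Integration by parts shows that the functionals
$$
b\mapsto[A^{-1}\zeta^0]\,(Y_ib/S),\qquad i=1,2,
$$
vanish on the range of $\cL$. They do not vanish on $\zeta-\zeta^{-1}$ and on $A^{-1}(\zeta+\zeta^{-1})$, respectively. These are the terms measured by the critical equations of $\beta_{-2}$ and $\alpha_{-3}$, so those two entries vanish as well.
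\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Let $J-k=2mp+1\in\mathcal G$ be large, so that $p$ is large, and suppose that $\cA_{J,k}\ne0$. The value $\tau_*$ corresponding to $c_{J,k}$ has $|\tau_*|=1/p$, because $p\nmid4Jk$. So it is a pole. Put
$$
\Psi=\sum_{N\le\ell}(\pp w_{N,n})A^N\zeta^n,
$$
and let $\Psi_n$ be its $n$-th harmonic. In $\|\cdot\|_*$ we now include the supremum over $|\tau-\tau_*|=p^{-20}$. By Lemma~\ref{apriori}, high factors satisfy $\|w_{N,n}\|r^N\le p^{-p/11}$.

Take principal parts in \eqref{recw}. The estimates (b) and (c), with $s$ replaced by $r$ and $\lambda\equiv1$, give $\|\Psi_n\|_*\le p^{-1/2}\|\Psi\|_*$ for nonresonant $n$. So the norm of $\Psi$ is attained at some resonant $n=\nu\pm1$.

The following changes in \eqref{recw} cause an error of at most $p^{-14}\|\Psi\|_*$: omitting monomials with two or more high factors, omitting those with $j>30$ in (b), and replacing $\tau$ by $\tau_*$ in $d_{N,n}$ and in the factors which are not high. For $|n|_\infty>p/2$ and $N\le\ell$, what remains is the equation $[A^N\zeta^n]\cL_0\Psi=0$, with $\cL_0$ taken at $\tau_*$. For nonresonant $n$ in this range it gives
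$$
\|\Psi_n\|_*\le\max\Bigl\{p^{-14}\|\Psi\|_*,\ \max_{n'}r^{\max\{2,|n-n'|_\infty\}}\|\Psi_{n'}\|_*\Bigr\}.
$$
By iteration, $\|\Psi_n\|_*\le p^{-14}\|\Psi\|_*$ for $33\le|n-\nu|_\infty\le61$. The terms of $\cL_0\Psi$ of degree $N>\ell$ have norm at most $p^{-L/400}$ by Lemma~\ref{top}. Lemma~\ref{linear}, applied to $\Pi\Psi$, therefore yields
$$
\|\Psi\|_*\le p^4\max\{p^{-14}\|\Psi\|_*,\ p^{-L/400}\}.
$$
Hence $\|\Psi\|_*\le p^{4-L/400}$. One coefficient of $\Psi$, of degree $J+k=o(L)$, is $\cA_{J,k}/(4Jk(\tau-\tau_*))$. So $|\cA_{J,k}|\le p^{-L/500}$. This contradicts Lemma~\ref{height}, because $J\log^2J=o(L)$.
\end{proof}

Call a set of integers \emph{thick} if, for every residue class and every $\beta>0$, its members in that class fill a proportion of $[X,(1+\beta)X]$ which is bounded below as $X\to\infty$. Then
\begin{equation}\label{thick}
\{J:\cA_{J,k}=0\}\ \text{ is thick for every }k\ge1.
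\end{equation}
Indeed, this set contains all large $J$ with $J-k$ even. For odd $J-k$, count the numbers $2mp+1$ in the interval and in the given class, with $X^{0.995}\le p\le X^{0.999}$. They belong to $\mathcal G$, different $p$ give different numbers, and $\sum1/p$ over this range is bounded below by Mertens' theorem.

\section{Continuation part of Theorem~\ref{main} and Theorem~\ref{painleve}}\label{sec:cont}

In this section $f$ is any convergent series with the property \eqref{thick}. Write $V=\sum_kV_k(Z)W^k$. From now on $Z=e^x$ and $\partial=d/dx=Z\,d/dZ$. Then $V_0=v$, and we put $g=\partial v$. We have
\begin{equation}\label{gq}
F(v)=\tfrac12g^2,\qquad f(v)=\partial g,\qquad q=\partial^2g/g .
\end{equation}
Let $\varphi(Z,\lambda)=1+\sum_{j\ge1}\varphi_j(\lambda)Z^j$ solve
\begin{equation}\label{jost}
(\partial^2+2\lambda\partial)\varphi=(q-1)\varphi .
\end{equation}
Then $\psi_\lambda=e^{\lambda x}\varphi$ solves the Schr\"odinger equation $\partial^2\psi-(q-1)\psi=\lambda^2\psi$. Moreover $g=\psi_1$ and $V_1=\varphi(\cdot,-c)$. Put $\rho_j=\cA_{j,1}/(2j)$, which is defined for all $j\geq1$. Let $R$ be the radius of convergence of $\sum\rho_jZ^j$.

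\begin{lem}\label{gasymov}
We have $R>0$. For $-2\lambda\notin\{1,2,\dots\}$ the function $\varphi(\cdot,\lambda)$ is meromorphic in $|Z|<R$. So are $g$ and $q$, and $(q-1)\,dx$ has no residues there. For all $R_1<R$ outside a discrete set and all large $j$,
\begin{equation}\label{rho}
-\frac{2\rho_j}{j}=\frac1{2\pi i}\oint_{|Z|=R_1}Z^{-j}\varphi(Z,j/2)^{-2}\,\frac{dZ}Z .
\end{equation}
\end{lem}

\begin{proof}
Since $j(j+2\lambda)\varphi_j=[Z^j](q-1)\varphi$, each $\varphi_j$ is rational in $\lambda$, has simple poles, and vanishes at infinity. The residue of $\varphi$ at $\lambda=-j/2$ solves \eqref{jost} and begins with $\rho_jZ^j$. Hence, as formal series in $Z$,
\begin{equation}\label{pf}
\varphi(Z,\lambda)=1+\sum_{j\ge1}\frac{\rho_jZ^j}{\lambda+j/2}\,\varphi(Z,j/2).
\end{equation}
The Wronskian identity $\partial(\psi_{-\lambda}/\psi_\lambda)=-2\lambda\psi_\lambda^{-2}$ gives
$$
(j-2\lambda)[Z^j]\frac{\varphi(Z,-\lambda)}{\varphi(Z,\lambda)}=-2\lambda[Z^j]\varphi(Z,\lambda)^{-2}.
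$$
Letting $\lambda\to j/2$ and using \eqref{pf} we obtain $2\rho_j=-j[Z^j]\varphi(Z,j/2)^{-2}$. On a small disc $\varphi$ is close to $1$, uniformly in $\lambda>0$. So $R>0$.

For $\lambda=i/2$, $i\geq1$, equation \eqref{pf} is a linear system for the sequence $(\varphi(Z,i/2))_i$. Its matrix $(2\rho_jZ^j/(i+j))_{i,j}$ is compact on $\ell^\infty$, holomorphic in $|Z|<R$, and zero at $Z=0$. By the analytic Fredholm theorem the sequence is a meromorphic $\ell^\infty$-valued function. So \eqref{pf} holds for meromorphic functions in $|Z|<R$. Letting $\lambda\to\infty$ in \eqref{jost} gives $q-1=2\partial\sum_j\rho_jZ^j\varphi(Z,j/2)$, which is a derivative.

Finally, take a circle $|Z|=R_1$ which avoids the poles. On it $\varphi(Z,\lambda)\ne0$ for large $\lambda>0$. The Wronskian argument applies to the Laurent coefficients on this circle and gives \eqref{rho}.
\end{proof}

We need the following fact about zeros of coefficient sequences. It is proved in the Appendix.

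\begin{lem}\label{zeros}
Let $\xi_1,\dots,\xi_I$ have modulus $1$. Let $\phi_1,\dots,\phi_I$ be holomorphic for large $z$ in the sector $|\arg z|<\pi/4$, with $|\phi_i(z)|\le e^{o(|z|)}$. Suppose that
$$
b_j=\sum_i\xi_i^j\phi_i(j)+O(e^{-\kappa j}),\qquad\kappa>0,
$$
and that $b_j=0$ on a thick set. Then $\limsup|b_j|^{1/j}<1$.
\end{lem}

\begin{lem}\label{extend}
If $q$ has the continuation property assumed in Theorem~\ref{painleve}, then $R>R_0$.
\end{lem}

\begin{proof}
Suppose that $R\le R_0$. Then $q$ is holomorphic on an annulus $R_1\le|Z|\le R_2$ with $R_1<R<R_2$, except on finitely many radial cuts. These run outward from points $Z_i=e^{x_i}$ with $|Z_i|=R$. We choose $R_1$ as in Lemma~\ref{gasymov}.

Let $\lambda\to\infty$ with $|\arg\lambda|<\pi/4$. By \eqref{pf}, $\varphi-1$ and $\partial\varphi$ are $O(1/\lambda)$ on $|Z|=R_1$. Along outward radii, \eqref{jost} is a Volterra equation with kernel $(1-e^{-2\lambda s})/(2\lambda)=O(1/\lambda)$. Hence $\varphi\to1$ uniformly on compact subsets of the cut annulus.

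In \eqref{rho} we move the contour to $|Z|=R_2$, with a notch around each cut. In the variable $x$ the notch is the polygon through $x_i+a-ib$, $x_i-\eta$ and $x_i+a+ib$, where $a=\log(R_2/R)$ and $0<b\le a$ is small. This gives
$$
-\frac{2\rho_jR^j}j=\sum_i\Bigl(\frac R{Z_i}\Bigr)^j\phi_i(j)+O(e^{-aj}),\qquad
\phi_i(z)=\frac1{2\pi i}\int_{\rm notch}\frac{e^{-z(x-x_i)}}{\varphi(e^x,z/2)^{2}}\,dx .
$$
For large $z$ we may replace $\eta$ by any smaller fixed number without changing $\phi_i(z)$. So $\phi_i(z)=O(e^{\eta|z|})$ for every $\eta>0$. By \eqref{thick} and Lemma~\ref{zeros}, $\rho_jR^j$ decays exponentially. This contradicts the definition of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{painleve}]
Theorems~\ref{gapthm} and \ref{arith} give \eqref{thick}. Now apply Lemmas~\ref{extend} and \ref{gasymov}.
\end{proof}

For algebraic potentials we use two classical facts about autonomous first order algebraic differential equations, cf.~\cite[Chapter XIII]{ince} and \cite{erem}. By a theorem of Painlev\'e, a solution can be continued along every path in $\C$ and meets only algebraic singularities. A solution which is meromorphic in $\C$ is rational, or rational in some $e^{ax}$, or elliptic.

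\begin{lem}\label{rational}
If $P(F,F')=0$ with $P\ne0$, then $R=\infty$ and $g$ is a rational function of $Z$. Moreover $q(\infty)=1$, and $\varphi$ is rational in $(Z,\lambda)$.
\end{lem}

\begin{proof}
By \eqref{gq} we have $P(g^2/2,\partial g)=0$. Suppose that $R<\infty$. Then $g$, and with it $q$, has a convergent Puiseux expansion at each point of $|Z|=R$. By compactness, Lemma~\ref{extend} applies with $R_0=R$, which is absurd. So $g$ is meromorphic in $x\in\C$. It has period $2\pi i$, and $g\sim e^x$ as $\operatorname{Re}x\to-\infty$. Hence it is rational in $e^{ax}$ with $a\in\Q$, and therefore rational in $Z$.

Now $Z=\infty$ is a regular singular point of \eqref{jost}, so the meromorphic function $\varphi(\cdot,\lambda)$ is rational. Its poles in $\C$ are poles of $q$, and the indicial equation bounds their orders. If $\varphi$ behaves like $Z^m$ at infinity, then $m(m+2\lambda)=q(\infty)-1$. For $\lambda$ outside a countable set this forces $m=0$ and $q(\infty)=1$. So $\varphi(\cdot,\lambda)$ lies in a fixed finite-dimensional space of rational functions. Since its Taylor coefficients are rational in $\lambda$, so is $\varphi$.
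\end{proof}

\section{Classification part of Theorem~\ref{main}}\label{sec:class}

We keep the assumptions of Lemma~\ref{rational}. Let $\Sigma$ be the set of zeros and poles of $g$ in $\C\setminus\{0\}$. The functions $f^{(k)}(v)=(g^{-1}\partial)^{k-1}q$ are rational, and their finite poles lie in $\Sigma$. For $k\ge2$,
\begin{equation}\label{row}
(\partial^2-2kc\,\partial+k^2-q)V_k=E_k,
\end{equation}
where $E_k$ is $f^{(k)}(v)V_1^k/k!$ plus a polynomial in $V_1,\dots,V_{k-1}$ and the $f^{(i)}(v)$ with $2\le i<k$. The homogeneous equation has the solutions $e^{kcx}\psi_{\pm\mu}$ with
$$
\mu^2=k^2(c^2-1)+1 .
$$

\begin{lem}\label{rows}
For $k\ge2$ the function $V_k$ is rational in $(Z,c)$, and its finite poles in $Z$ lie in $\Sigma$. At each point of $\Sigma$, and identically on the above conic,
\begin{equation}\label{res}
\Res\,e^{-kcx}E_k\,\psi_{-\mu}\,dx=0 .
\end{equation}
\end{lem}

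\begin{proof}
By induction, $E_k$ is rational with finite poles in $\Sigma$. The conic is rationally parametrized by $J=kc+\mu$, with $c=c_{J,k}$. Let $J$ be a large integer. The part of $V_k$ of degree less than $J$ solves \eqref{row} up to the error $\cA_{J,k}Z^J+O(Z^{J+1})$. We multiply by the adjoint solution $Z^{-J}\varphi(Z,-\mu)$ and take the constant term. Together with the residue theorem this gives
$$
\cA_{J,k}=[Z^J]\,E_k\,\varphi(Z,-\mu)=-\sum_{Z_i\in\Sigma}Z_i^{-J}\mathcal R_i(J).
$$
Here $Z_i^{-J}\mathcal R_i(J)$ is the residue \eqref{res} at $Z_i$, and $\mathcal R_i$ is rational.

After clearing denominators, the sum is a linear recurrence sequence. By the Skolem-Mahler-Lech theorem \cite{lech}, its zero set is a finite union of arithmetic progressions up to a finite set. By \eqref{thick} it must contain all large $J$. Hence every $\mathcal R_i$ vanishes, which is \eqref{res}.

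Since \eqref{res} holds for both signs of $\mu$, variation of constants produces no logarithms. So for generic $c$ the function $V_k$ is meromorphic in $\C$, with poles of bounded order. At the regular singular point $\infty$ the exponents $kc\pm\mu$ are not integers, so the growth of $V_k$ is bounded by that of $E_k$. Rationality in $(Z,c)$ follows as in Lemma~\ref{rational}.
\end{proof}

To evaluate \eqref{res} for large $c$ we need one explicit residue, which is computed in the Appendix.

\begin{lem}\label{bessel}
Let $l\ge1$, and let $K(y)=e^{-y}(1+b_1y^{-1}+\dots+b_ly^{-l})$ solve $K''=(1+l(l+1)y^{-2})K$. If $\nu=l+1$, or if $\nu=-l$ and $l\ge2$, then
$$
\Res_{y=0}\,y^{-\nu-3}K(y)^2K(2y)\,dy\ne0 .
$$
\end{lem}

\begin{lem}\label{simple}
All zeros and poles of $g$ in $\Sigma$ are simple. If $Z_0\in\Sigma$ is a zero, then $g(Z_0^2/Z)=-g(Z)$.
\end{lem}

\begin{proof}
Let $g$ have order $\nu$ at $Z_0=e^{x_0}\in\Sigma$, and put $\xi=x-x_0$. Suppose that $\nu\ne\pm1$, and write $\nu=l+1$ or $\nu=-l$ with $l\ge1$. Then $q\sim l(l+1)\xi^{-2}$, and $f''(v)=\partial q/g$ is asymptotic to a nonzero multiple of $\xi^{-\nu-3}$.

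Expand $\varphi=\sum_{i\ge0}\chi_i\lambda^{-i}$ at $\lambda=\infty$. Then $\chi_0=1$ and $2\partial\chi_{i+1}=(q-1)\chi_i-\partial^2\chi_i$. So $\chi_i$ has a pole of order at most $\min\{i,l\}$ at $x_0$. Put $\xi=y/c$ and let $c\to\infty$ with $\mu/c\to2$. Uniformly on $|y|=1$,
$$
e^{-c\xi}\varphi(Z,-c)\to K(y),\qquad e^{-\mu\xi}\varphi(Z,-\mu)\to K(2y).
$$
Since $E_2=\frac12f''(v)\varphi(Z,-c)^2$, equation \eqref{res} with $k=2$ contradicts Lemma~\ref{bessel}.

Now let $\nu=1$. Then $q$ has at most a simple pole at $x_0$, and no residue by Lemma~\ref{gasymov}. So $q$ and $\varphi$ are regular there, and $\varphi(Z_0,\lambda)\ne0$ for large $|\lambda|$. Suppose that $f'(v),\dots,f^{(k-1)}(v)$ are regular at $x_0$. Then so are $V_1,\dots,V_{k-1}$, and $f^{(k)}(v)$ has at most a simple pole. By \eqref{res} this pole is absent. Thus all derivatives of $q$ with respect to $v$ are regular at $x_0$.

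As $v-v(x_0)$ has a double zero, this means that $q$ is locally a holomorphic function of $v$. The same then holds for $\partial^2v$, whose derivative with respect to $v$ is $q$. So $v$ solves a regular autonomous second order equation with $\partial v(x_0)=0$, and it is even about $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{gapthm}, \eqref{gap} holds. Suppose that $f\ne\frac12\sin2u$.

\smallskip\noindent
\emph{Step 1: Reduction to arithmetic $f$.} Near $0$ we can write $F=\Psi(f)$ with an algebraic power series $\Psi$. Then $f'=\Phi(f)$, where $\Phi(z)=z/\Psi'(z)$ is algebraic too. We use Eisenstein's theorem, cf.~\cite[Section 11.4]{bg}. The coefficients of an algebraic series lie in a finitely generated ring. Over a number field, $\Phi(Dz)$ has integral coefficients for some $D\in\N$.

Take a finitely generated $\Q$-algebra containing the coefficients of $\Phi$ and $P$. Adjoin the inverses of a nonzero coefficient of $P$ and of a nonzero coefficient of $f-\frac12\sin2u$. By the Nullstellensatz this algebra has a homomorphism to a number field. Condition \eqref{gap} is preserved, since it says that certain polynomials over $\Q$ in the $f_n$ vanish. So we may assume that $P$ and $f$ are defined over a number field. The equation $f'=\Phi(f)$ then shows that all conjugates of $f$ converge and that $D^nf^{(n)}(0)$ is integral. Hence $f$ is arithmetic, and \eqref{thick} holds.

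\smallskip\noindent
\emph{Step 2: Identification of $g$.} By Lemma~\ref{rational}, $g=Z+\dots$ is an odd rational function. It behaves like $Z^{\pm1}$ at infinity, because $q(\infty)=1$.

Suppose that $g$ has a zero $Z_0\in\Sigma$. For any other zero $Z_1\in\Sigma$, Lemma~\ref{simple} gives $g(Z_1^2Z/Z_0^2)=g(Z)$, so $Z_1=\pm Z_0$. Put $Z=Z_0e^\xi$. Then $\sinh\xi/g$ is a Laurent polynomial in $e^{2\xi}$ which is even in $\xi$ and grows like $e^{2|\xi|}$ on the real axis. Thus
$$
g=\frac{C\sinh\xi}{\cosh^2\xi-a^2},
$$
where $a^2\ne0,1$ because the zeros and poles are simple. Near a point $\xi_1$ with $\cosh\xi_1=a$, this is a multiple of
$$
\frac1{\xi-\xi_1}+\frac1{2a\sinh\xi_1}+O(\xi-\xi_1).
$$
So $q=\partial^2g/g$ has a nonzero residue there, contrary to Lemma~\ref{gasymov}.

Hence $g$ has no zero in $\Sigma$, and $g=Z/(1+bZ^2)$. The equation $\partial g=f(v)$ at order $Z^3$ gives $b=\frac14$. Then $v=2\arctan(Z/2)$, $g=\sin v$ and $f(v)=\frac12\sin2v$. This is a contradiction.
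\end{proof}

\section*{Appendix}

We supply the proofs of Lemmas~\ref{zeros} and \ref{bessel}. The first uses two known results. For a complex polynomial $T$ and $\eta>0$, the set $\{y\in\R:|T'(y)/T(y)|>\eta\}$ has measure at most $C\deg T/\eta$, cf.~\cite[Section 5.6]{be}. By Szemer\'edi's theorem \cite{sz}, for given $I$ and $\gamma>0$ and for large $H$, any $\gamma H$ integers in an interval of length $H$ contain an arithmetic progression of length $I$.

\begin{proof}[Proof of Lemma~\ref{zeros}]
After restricting to a residue class, merging terms and reindexing, we may assume that no $\xi_i/\xi_{i'}$ with $i\ne i'$ is a root of unity. Suppose that $|b_X|\ge e^{-o(X)}$ along a sequence $X\to\infty$.

Consider the subharmonic functions $X^{-1}\log|\phi_i(Xz)|$ on $|z-1|<\frac12$. Along a subsequence, each of them tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$ to a subharmonic function $\le0$. By the maximum principle such a limit is identically zero or everywhere negative. Unless the limit is zero, $\phi_i$ is exponentially small on $|z-X|\le X/4$, and we move that term into the error. At least one term remains, because of the lower bound on $b_X$.

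Each remaining $\phi_i$ has $o(X)$ zeros $z_m$ in $|z-X|<X/3$. Write $\phi_i=Te^{G}$ there, with $T=\prod_m(z-z_m)/X$. The mean of $\bigl|\log|T|\bigr|$ is $o(X)$, both over this disc and over $[X,1.2X]$. Hence $\operatorname{Re}G=o(X)$ and $G'=o(1)$ on $|z-X|\le X/4$.

Fix a large $H$. For all $y\in[X,1.2X]$ outside a set of measure $o(X)$ we have
$$
|\phi_i(y)|\ge e^{-o(X)},\qquad \frac{T'(y)}{T(y)}=o(1),\qquad \sum_m|y-z_m|^{-2}=o(1).
$$
For the last relation, discard the points within distance $1$ of a zero and integrate over the rest. It follows that $\phi_i(y+s)=(1+o(1))\phi_i(y)$ for $0\le s\le H$.

By thickness there is $\gamma>0$, independent of $H$, such that for a positive proportion of these $y$ the interval $[y,y+H]$ contains $\gamma H$ zeros of $b_j$. For large $H$ these include a progression whose length is the number of remaining terms. The associated Vandermonde matrices are invertible, and there are finitely many of them. Hence
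$$
\max_i|\phi_i(y)|\le o(1)\max_i|\phi_i(y)|+O(e^{-\kappa'X})
$$
with some $\kappa'>0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bessel}]
The function $K$ is neither even nor odd. So it is the sum of two nonzero Frobenius series, of opposite parity, which begin with $y^{-l}$ and $y^{l+1}$. Write $K(2y)=H^-+H^+$ accordingly, with $H^-=\sum H_ky^k$, and let $K^2=\sum w_ky^k$. The even part of $K^2$ begins with $w_{-2l}\ne0$, and the odd part with $w_1\ne0$. The differential equations for $K^2$ and $K(2y)$ give
$$
(k+1)(k-2l)(k+2l+2)w_{k+2}=4kw_k,\qquad (k-l-1)(k+l)H_k=4H_{k-2}.
$$
For $\nu=-l$ the part $H^+$ contributes nothing to the residue. For $\nu=l+1$ it contributes as much as $H^-$, because $y^{-l-4}K(y)^2K(-2y)$ has no residue. So it suffices to show that the contribution of $H^-$ is nonzero. It equals $\sum_{r=0}^{l+1}T_r$, where $T_r=w_{\nu-l+2r}H_{l+2-2r}$. We have $T_0\ne0$ and
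$$
T_{r+1}=\frac{r-\frac12}{r+1}\,\kappa_rT_r,\qquad
\kappa_r=\frac{l+1-r}{l-r-\frac12}\cdot
\begin{cases}\dfrac{l-r}{2l-r},&\nu=-l,\\[3mm] \dfrac{r+\frac12}{r+l+\frac32},&\nu=l+1.\end{cases}
$$
The products $\prod_{i<r}(i-\frac12)/(i+1)$ are the Taylor coefficients of $\sqrt{1-z}$. Their moduli for $r\ge1$ are positive and add up to $1$. Hence the finite sum $\sum T_r$ is nonzero as soon as $|\kappa_0\cdots\kappa_r|\le1$ for all $r\le l$.

Let $\nu=-l$. For $l\ge3$ we have $0\le\kappa_r\le1$. For $l=2$ the sum is $(1-\frac12-\frac16)T_0\neq0$.

Let $\nu=l+1$. Then $|\kappa_r|\le1$ for $r\ne l-1$, and $|\kappa_{l-1}|\le2$. Moreover $\kappa_0=\frac45$ for $l=1$, and $0<\kappa_0\le\frac27$ for $l\ge2$. So all the products have modulus at most $1$.
\end{proof}

\end{document}
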